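\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\K}{\mathcal K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Dq}{\cD_q(G)}
\newcommand{\Oq}{\cO_q(G)}
\newcommand{\HK}{\operatorname{HK}}
\newcommand{\dHK}{\mathbf{HK}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\rH}{\operatorname{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\SL}{\mathrm{SL}}
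\newcommand{\GL}{\mathrm{GL}}
\newcommand{\un}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\wt}{\widetilde}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}
\newcommand{\defterm}[1]{\textbf{#1}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\title{The derived quantum Harish-Chandra isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Ext algebra of the derived universal quantum Hotta--Kashiwara module, for every connected reductive group $G$ and every $q$ which is not a root of unity. The answer is the $q$-deformation of the Li--Nadler--Yun formula for functions on the derived commuting stack. In contrast with that formula, it does not lift to chains: the dg algebra of endomorphisms is formal if, and only if, all simple factors of $G$ have type $A_1$. We compute the first higher product explicitly. In skein theory, these results describe the derived $G$-skein algebra of the 2-torus.
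\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The classical Harish-Chandra isomorphism}
Let $G$ be a connected reductive group with Lie algebra $\mathfrak g$, maximal torus $H$, Cartan subalgebra $\fh$ and Weyl group $W$. By a theorem of Levasseur and Stafford \cite{LS}, taking radial parts identifies the Hamiltonian reduction of $\cD(\mathfrak g)$ with $\cD(\fh)^W$. The moment map involved is not flat, and the reduction is the degree zero homology of a dg algebra. The same is true for the commutator map $G\times G\to G$, whose derived reduction is the algebra of functions on the derived stack $\mathrm{Loc}_G(T^2)$ of local systems on the 2-torus.

Let us recall the description of this algebra. Regard $z\in\pi_1([G,G])$ as a central element of the simply connected cover of $[G,G]$. Let $L_z\subset G$ be the standard Levi subgroup with simple roots those $\alpha_i$ whose fundamental weight satisfies $\omega_i(z)\ne1$. Put
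\[
H_z=L_z/[L_z,L_z],\qquad \fh_z=\operatorname{Lie}H_z,\qquad W_z=N_G(L_z)/L_z .
\]
For $z=1$ these are $H$, $\fh$ and $W$. From a universal form of Bezrukavnikov's equivalence, Li, Nadler and Yun \cite{LNY} deduced a quasi-isomorphism
\begin{equation}\label{eq:LNY}
\cO(\mathrm{Loc}_G(T^2))\simeq\prod_{z\in\pi_1([G,G])}\big(\cO(H_z\times H_z)\ot\ext\fh_z^*\big)^{W_z},
\end{equation}
where $\fh_z^*$ has homological degree one and the differential on the right is zero. For simply connected $[G,G]$ this had been conjectured by Berest, Ramadoss and Yeung \cite{BRY}. Note that \eqref{eq:LNY} makes two assertions: it computes the homology of a dg algebra, and it says that this dg algebra is formal.

\subsection{The derived quantum Harish-Chandra isomorphism}
In this paper we decide what becomes of both assertions upon $q$-deformation. We work over an algebraically closed field $\K$ of characteristic zero, with $q\in\K^\times$ not a root of unity.

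The algebra $\Dq$ of quantum differential operators has a quantum moment map $\Oq\to\Dq$. Gunningham, Jordan and Vazirani \cite{GJV} introduced the universal Hotta--Kashiwara module $\HK=\Dq\ot_{\Oq}\K$. For $G=\GL_N$ or $\SL_N$ and generic $q$, their main theorem identifies $\End(\HK)$ with an antispherical double affine Hecke algebra, and so gives
\begin{equation}\label{eq:GJV}
\End(\HK)\cong\cD_q(H)^W ,
\end{equation}
where $\cD_q(H)$ is the quantum torus. They conjecture \eqref{eq:GJV} for all $G$. We study the \defterm{derived universal Hotta--Kashiwara module} and its dg algebra of endomorphisms,
\[
\dHK=\Dq\ot^{\mathbb L}_{\Oq}\K,\qquad \cA_G\simeq\mathbb R\!\End(\dHK).
\]
An explicit model for $\cA_G$ is given in Definition \ref{def:A}. Our first main result says that the homological half of \eqref{eq:LNY} deforms.

\begin{theorem}\label{thm:A}
For every connected reductive group $G$ there is an isomorphism of graded algebras
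\[
\Ext^{-\bullet}(\dHK,\dHK)=\rH_\bullet(\cA_G)\cong\prod_{z\in\pi_1([G,G])}\big(\cD_q(H_z)\ot\ext^\bullet\fh_z^*\big)^{W_z}.
\]
\end{theorem}

If $[G,G]$ is simply connected, the right hand side is $(\cD_q(H)\ot\ext\fh^*)^W$, and the degree zero part of the theorem is \eqref{eq:GJV}. Our second main result says that the other half of \eqref{eq:LNY} almost never deforms.

\begin{theorem}\label{thm:B}
Let $G$ be a connected reductive group. The dg algebra $\cA_G$ is formal if, and only if, every simple factor of $G$ has type $A_1$.
\end{theorem}

Thus the direct $q$-analogue of \eqref{eq:LNY} is false for $\GL_N$ and $\SL_N$ whenever $N\ge3$. We can also name the obstruction. The product in Theorem \ref{thm:A} comes from a product of dg algebras, and we write $\cA_G^1$ for the factor with $z=1$. In Section \ref{sec:HH} we attach to each positive root $\beta$ an explicit Hochschild class $\zeta_\beta\in\HH^2(\cD_q(H)^W,\cD_q(H))$.

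\begin{theorem}\label{thm:C}
The dg algebra $\cA^1_G$ has a minimal $A_\infty$-model on $(\cD_q(H)\ot\ext\fh^*)^W$ in which $m_3=0$, and in which the restriction of $m_4$ to $\cD_q(H)^W$ has class
\[
\pm\frac14\sum_{\beta,\gamma>0}(\zeta_\beta\cup\zeta_\gamma)\ot(\beta\wedge\gamma)\ \in\ \HH^4\big(\cD_q(H)^W,\cD_q(H)\big)\ot\ext^2\fh^* .
\]
This class is nonzero if $G$ has a simple factor of rank at least two.
\end{theorem}

\begin{remark}
For $G=\SL_3$, $\mathrm{Sp}_4$ and $G_2$ the homology lies in degrees $0,1,2$. So $m_n=0$ for $n\geq5$, and $m_4$ vanishes unless all its inputs have degree zero. In these cases Theorem \ref{thm:C} determines $\cA_G$ up to quasi-isomorphism. In higher rank we do not determine the remaining higher products.
\end{remark}

\subsection{Skeins dictionary}
Under the comparison between skein categories and factorization homology \cite{BZBJ,Cooke}, the module $\HK$ corresponds to the empty object on $T^2$. Bai \cite{Bai} has developed the derived version of this dictionary, and expresses derived skein algebras as derived quantum Hamiltonian reductions. In this language $\cA_G$ is the derived $G$-skein algebra of $T^2$.

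\begin{corollary}
The homology of the derived $G$-skein algebra of $T^2$ is given by Theorem \ref{thm:A}. It is nonzero exactly in degrees $0,\dots,\dim H$. The derived skein algebra is formal exactly when all simple factors of $G$ have type $A_1$.
\end{corollary}

For $G=\SL_2$ the degree zero part is the theorem of Frohman and Gelca \cite{FG}.

\subsection{Relation to earlier work}
For $\GL_N$, versions of \eqref{eq:GJV} with a second parameter are proved in \cite{VV,BJ,Wen}. Like \cite{GJV}, these papers concern degree zero. Our proofs use neither Schur--Weyl duality nor \eqref{eq:LNY}.

We compute $\cA_G$ as the Hochschild complex of the category of free quantum Harish-Chandra bimodules, by stratifying that category. This follows the strategy used by Gorsky, Hogancamp and Wedrich \cite{GHW} for Soergel bimodules. The stratification is a quantum counterpart of the semiorthogonal decompositions of quotient stacks in \cite{SVdB,BPT}. We obtain it from the Bernstein--Gelfand description of projective functors \cite{BG} and the reduction to codimension one which is familiar from deformed category $\cO$ \cite{Fiebig}.

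The higher product comes from the poles of the dynamical Weyl group of Tarasov, Varchenko and Etingof \cite{TV,EV}. It has a precedent in Gunningham's theorem \cite{Gun} that the Mackey filtration for equivariant $\cD(\mathfrak g)$-modules does not split in the derived category. The formula in Theorem \ref{thm:C} has the shape of the commutator in Drinfeld's presentation of graded Hecke algebras \cite{RS}.

\subsection{Structure of the paper}
Section \ref{sec:quantum} defines $\cA_G$ and reduces its study to groups with simply connected derived subgroup. Section \ref{sec:Verma} collects what we need on Verma modules and intertwiners. Section \ref{sec:Ext} proves Theorem \ref{thm:A}. Section \ref{sec:HH}, which concerns only the quantum torus, constructs the classes $\zeta_\beta$ and computes their products. Section \ref{sec:higher} proves Theorems \ref{thm:B} and \ref{thm:C}.

\section{Quantum groups and the derived Hotta--Kashiwara module}\label{sec:quantum}

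\begin{notation}
Fix a homomorphism $\Q\to\K^\times$, $a\mapsto q^a$, with $q^1=q$. It is injective. Let $X$ be the character lattice of $H$. Fix a positive definite $W$-invariant rational form on $X$ with $(\beta,\beta)\in2\Z$ for all roots $\beta$, and put $q_\beta=q^{(\beta,\beta)/2}$. We write $\mu\le\nu$ if $\nu-\mu$ is a sum of positive roots, and $\rho$ for the half-sum of the positive roots.

Let $R=\cO(H)$, with basis the characters $y^\lambda$, $\lambda\in X$. For $\mu\in X$ let $\tau_\mu$ be the automorphism $y^\lambda\mapsto q^{2(\lambda,\mu)}y^\lambda$ of $R$. We write the corresponding translation of $H$ as $t\mapsto t+\mu$. Set
\[
D=\cD_q(H)=\bigoplus_{\mu\in X}R\,x^\mu,\qquad B=\bigoplus_{\mu\in X}\Omega^\bullet(H)\,x^\mu,\qquad x^\mu r=\tau_\mu(r)x^\mu .
\]
Identifying $d\log y^\lambda$ with $\lambda\in\fh^*$, we have $B=D\ot\ext\fh^*$. All gradings are homological.
\end{notation}

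\subsection{The quantum coordinate algebra}
Let $U$ be the quantum group with generators $E_i,F_i,K_\lambda$ ($\lambda\in X$), with coproduct $\Delta E_i=E_i\ot K_{\alpha_i}+1\ot E_i$, $\Delta F_i=F_i\ot1+K_{-\alpha_i}\ot F_i$, and with $R$-matrix $\cR$. The category $\Rep_q(G)$ of finite-dimensional modules with weights in $X$ is semisimple. We write $V_\lambda$ for its simple objects, and $V[\mu]$ for weight spaces.

Embed $R$ in $U$ by $y^\lambda=q^{(2\rho,\lambda)}K_{2\lambda}$. Let $U^{\rm ev}$ be the subalgebra generated by $R$ and the elements $e_i=E_i$, $f_i=F_iK_{\alpha_i}$. We have
\[
\Delta e_i=e_i\ot K_{\alpha_i}+1\ot e_i,\qquad\Delta f_i=f_i\ot K_{\alpha_i}+1\ot f_i ,
\]
and $e_i$ commutes with $f_j$ up to a power of $q$ for $i\ne j$. When a simple root $\alpha=\alpha_i$ is fixed we write $e=e_i$, $f=f_i$, $Y=y^\alpha$. For $j\geq1$ there is $c_j\in\K^\times$ such that
\begin{equation}\label{eq:sl2}
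ef^j=q_\alpha^{-2j}f^je+c_jf^{j-1}(1-q_\alpha^{-2j}Y),\qquad
e^jf=q_\alpha^{-2j}fe^j+c_j(1-q_\alpha^{-2j}Y)e^{j-1}.
\end{equation}

We identify $\Oq=\bigoplus_\nu V_\nu\ot V_\nu^*$ with its image under the Rosso homomorphism, which evaluates matrix coefficients on the second leg of $\cR_{21}\cR$. The following facts are standard \cite{Joseph}.
\begin{itemize}
\item $\Oq$ is a subalgebra of $U^{\rm ev}$, and $\Delta(\Oq)\subset\Oq\ot U$.
\item If $u\in V_\nu[\eta]$ and $\xi\in V_\nu^*$, then $u\ot\xi$ acts on a highest weight vector as $\xi(u)K_{2\eta}$, up to terms of lower weight.
\item The action on highest weight vectors identifies the central subalgebra $Z=\Oq^G$ with $R^W$.
\end{itemize}

\subsection{The quantum Harish-Chandra category}
\begin{definition}
The category $\cC=\cC_G$ of \defterm{free Harish-Chandra bimodules} has as objects the finite words in the $V_\lambda$, regarded as tensor products. Its morphisms are
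\[
\Hom_\cC(V,V')=\{a\in\Oq\ot\Hom_\K(V,V')\mid a\Delta(u)=\Delta(u)a\text{ for all }u\in U\}.
\]
It is strict monoidal, with $a\ot b=(a\ot1)\cdot(\Delta\ot\id)(b)$.
\end{definition}

This is the category of free $\Oq$-modules internal to $\Rep_q(G)$, or the skein category of the annulus \cite{BZBJ,Cooke}. It is rigid, and composition is $Z$-bilinear. A morphism $a$ gives a map $N\ot V\to N\ot V'$ for every $U^{\rm ev}$-module $N$, naturally in $N$.

\subsection{The derived endomorphism algebra}
\begin{definition}\label{def:A}
Let $\cA_G=C_\bullet(\cC)$ be the Hochschild complex of $\cC$ over $\K$, with
\[
C_n(\cC)=\bigoplus_{V_0,\dots,V_n}\Hom_\cC(V_1,V_0)\ot\Hom_\cC(V_2,V_1)\ot\cdots\ot\Hom_\cC(V_0,V_n).
\]
The tensor product of $\cC$ makes this a simplicial algebra, hence a dg algebra under the shuffle product. We denote its differential by $\partial$.
\end{definition}

Let us explain why this is $\mathbb R\!\End(\dHK)$. By the derived category of strongly equivariant $\Dq$-modules we mean the factorization homology over $T^2$ of the derived category of $\Rep_q(G)$. Its distinguished object is $\dHK$ \cite{BZBJ,Bai}. By excision it is the categorical trace of the monoidal category attached to the annulus. Since $\Rep_q(G)$ is semisimple, the latter is the category of dg modules over $\cC$. Finally, for a rigid compactly generated monoidal dg category, the endomorphism algebra of the image of the unit in the trace is the Hochschild complex, with the product induced by the monoidal structure \cite[Theorem 3.8.5]{GKRV}; see also \cite{GHW}. Passing to the opposite algebra is harmless, as $B\cong B^{\rm op}$ equivariantly for $W$. The proofs below use only Definition \ref{def:A}.

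\subsection{Isogenies}\label{sec:isog}
A central element $z\in G$ acts on $U^{\rm ev}$ by $y^\lambda\mapsto\lambda(z)y^\lambda$, fixing the $e_i$ and $f_i$. It multiplies $V_\nu\ot V_\nu^*\subset\Oq$ by $\nu(z)$, and so defines a strict monoidal automorphism of $\cC$ fixing all objects. Let $C_\bullet(\cC,z)$ be the twisted Hochschild complex, in which the last face map is $(a_0,\dots,a_n)\mapsto(z(a_n)a_0,a_1,\dots,a_{n-1})$. It is again a dg algebra. We denote its homology by $\HH_\bullet(\cC,z)$.

Write $G=\wt G/\Pi$, where $\wt G$ is the product of a simply connected semisimple group and a torus, and $\Pi$ is finite and central. Then $\Pi\cap[\wt G,\wt G]=\pi_1([G,G])$. We use tildes for objects attached to $\wt G$. For $z\in\Pi$, the dg algebra $C_\bullet(\wt\cC,z)$ has two gradings by $\wt X/X$, one by the weights of the objects and one by the action of $\Pi$ on morphisms. Let $\cA^z_G$ be the part of degree zero for both.

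\begin{proposition}\label{prop:isog}
The inclusions define a quasi-isomorphism of dg algebras $\cA_G\to\prod_{z\in\Pi}\cA_G^z$.
\end{proposition}

\begin{proof}
Let $\cC'\subset\wt\cC$ be the full subcategory of objects with weights in $X$, regarded as an algebra with local units. The inclusion of $\cC_G$ in $(\cC')^\Pi$ is a Morita equivalence.

For dominant $\nu\in\wt X$, the element $\cR_{21}\cR$ is an automorphism of $V_\nu$ in $\wt\cC$ on which $\Pi$ acts by $\nu$; its inverse is given by the antipode of $\cO_q(\wt G)$. Any $V\in\cC'$ is a summand of $V\ot V_\nu\ot V_\nu^*\in\cC'$. So $\id_V$ is a composite in $\cC'$ of two morphisms on which $\Pi$ acts by $\nu$ and $-\nu$. As $\nu|_\Pi$ is arbitrary, the averaging idempotent of $\Pi$ generates $\cC'\rtimes\Pi$ as an ideal. Hence $(\cC')^\Pi$ is Morita equivalent to $\cC'\rtimes\Pi$.

Now apply the decomposition $\HH_\bullet(\cC'\rtimes\Pi)\cong\bigoplus_z\HH_\bullet(\cC',z)^\Pi$ \cite{Bar}, which is obtained by passing to Hochschild chains relative to $\K[\Pi]$. Each component of the resulting isomorphism is $|\Pi|^{-1}$ times the map induced by inclusion.
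\end{proof}

\section{Verma modules and intertwiners}\label{sec:Verma}

\begin{notation}
Until Section \ref{sec:proofA} we assume $G=\wt G$. Thus the $\omega_i$ lie in $X$, and every coroot is primitive. For a simple root subset $J$, the ring $R^{W_J}$ is regular; see Section \ref{sec:fixed}. In particular $R$ is faithfully flat over $Z$.
\end{notation}

\subsection{Deformed Verma modules}
Let $S$ be a commutative $R$-algebra. Let $\cO_S$ be the category of $X$-graded $U^{\rm ev}\ot S$-modules in which $r\in R\subset U^{\rm ev}$ acts in degree $\mu$ by the scalar $\tau_\mu(r)\in S$. It is stable under $-\ot V$. Let $M_S(\mu)$ be the Verma module with generator $v$ in degree $\mu$. The centre $Z$ acts on it by $\chi_\mu=\tau_\mu|_Z$. We call a module \defterm{standard} if it has a finite filtration by Verma modules. We write $M_S=M_S(0)$ and $M=M_R$. If $S$ is regarded as a point $t$ of $H$, we also write $M_{t+\mu}$ for $M_S(\mu)$.

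For $N\in\cO_S$ let $F_\mu(N)$ be the degree $\mu$ part of $N/\sum_if_iN$. The module $M\ot V$ is free on $v\ot V$ over the $R$-algebra generated by the $f_i$. So $F_\mu(M\ot V)=R\ot V[\mu]$, and each $a\in\Hom_\cC(V,V')$ has matrices
\[
F_\mu(a)\in R\ot\Hom_\K(V[\mu],V'[\mu]).
\]
Refine $\le$ to a total order. The submodules of $M\ot V$ generated by the degrees above a given one form a filtration which is preserved by morphisms. Its subquotients are the $M_R(\mu)\ot V[\mu]$, and $a$ acts on them by $\id\ot F_\mu(a)$. Tensoring this filtration with a second module, we find that
\begin{equation}\label{eq:triang}
\textstyle\bigoplus_\eta F_\eta(a\ot b)\text{ is block triangular, with diagonal blocks }F_\mu(a)\ot\tau_\mu F_\nu(b).
\end{equation}
Here the blocks are ordered by the weight $\mu$ of the first factor.

\begin{lemma}\label{lem:link}
\begin{enumerate}
\item Let $\fp\subset R$ be a prime of height at most one. Suppose that $\mu<\nu$ and $\chi_\mu\equiv\chi_\nu\bmod\fp$. Then $\mu=\nu-m\beta$ for a positive root $\beta$ and an integer $m\ge1$. Moreover, for $n=m-\pair\nu\beta$,
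\[
y^\beta-q_\beta^{2n}\in\fp,\qquad(\mu,\mu)-(\nu,\nu)=mn(\beta,\beta).
\]
The same holds, possibly after exchanging $\mu$ and $\nu$, if instead of $\mu<\nu$ we assume that $\nu-\mu$ is a nonzero element of the root lattice.
\item Let $S$ be a localization of $R$. If $\Ext^1(M_S(\mu),M_S(\nu))\ne0$, then $\mu<\nu$, and $\chi_\mu\equiv\chi_\nu$ modulo some height one prime of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The generic point $t$ of $\fp$ satisfies $t+\mu=w(t+\nu)$ for some $w\ne1$. So the homomorphism $t\mapsto w(t)t^{-1}$ has a fibre of codimension at most one, and $w$ is a reflection $s_\beta$. Evaluating characters, we get $q^{2(\lambda,\nu-\mu)}=y^\beta(t+\nu)^{\pair\lambda\beta}$ for all $\lambda\in X$. Taking $\pair\lambda\beta=0$ gives $\nu-\mu=m\beta$. Taking $\pair\lambda\beta=1$ gives $y^\beta(t+\nu)=q_\beta^{2m}$. The formula for the norms is immediate.

(2) Take a nonsplit extension and lift the generator of $M_S(\mu)$. Unless $\mu<\nu$, the lift is killed by all $e_i$ and splits the extension. So $\mu<\nu$, and by (1) there is a unique splitting over $\Frac R$. It is defined over $S_\fp$ whenever $\chi_\mu\not\equiv\chi_\nu\bmod\fp$. It is not defined over $S$, and the graded pieces are free over the normal ring $S$. So it has a pole along some height one prime.
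\end{proof}

Call a point $t\in H$, not necessarily closed, \defterm{nonintegral} if $y^\beta(t)\notin q_\beta^{2\Z}$ for all roots $\beta$. By Lemma \ref{lem:link}, the filtration of $M\ot V$ splits uniquely over the local ring of such a point:
\begin{equation}\label{eq:split}
M_t\ot V\cong\bigoplus_\mu M_{t+\mu}\ot V[\mu].
\end{equation}
Splitting $M_t\ot V\ot V'$ first in one step and then in two defines the fusion operator $J(t)$ on $V\ot V'$. It is a rational function of $t$, regular at nonintegral points. It preserves the total weight, is block unitriangular in the sense of \eqref{eq:triang}, and satisfies
\begin{equation}\label{eq:J}
J\cdot\textstyle\bigoplus_\eta F_\eta(a\ot b)=\big(\bigoplus_{\mu,\nu}F_\mu(a)\ot\tau_\mu F_\nu(b)\big)\cdot J .
\end{equation}

We need one consequence of the quantum Shapovalov determinant formula \cite[Proposition 1.9]{DCK}: over a field, $M_t$ is reducible if $y^\beta(t)=q_\beta^{2m}$ for some $\beta>0$ and $m\ge1$. The vanishing of the determinant persists when the generic parameter is specialized to our $q$.

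\begin{lemma}\label{lem:subgeneric}
Let $\fp$ be a height one prime containing $y^\beta-q_\beta^{2n}$, with $\beta>0$ and $n\ge0$, and let $\kappa$ be its residue field. Suppose that $m=n+\pair\mu\beta>0$, and let $L(\mu)$ be the simple quotient of $M_\kappa(\mu)$. Then $M_\kappa(\mu-m\beta)$ is simple, it occurs in $M_\kappa(\mu)$ with some multiplicity $c\ge1$, and for all $V$,
\[
\dim\Hom(M_\kappa\ot V,L(\mu))\le\dim V[\mu]-c\dim V[\mu-m\beta].
\]
\end{lemma}

\begin{proof}
The prime $\fp$ determines $\beta$ and $n$. By Lemma \ref{lem:link}(1), $M_\kappa(\mu-m\beta)$ is simple and
\[
\ch L(\mu)=\ch M_\kappa(\mu)-c\ch M_\kappa(\mu-m\beta).
\]
Here $c\ge1$ because $M_\kappa(\mu)$ is reducible. Since $n\ge0$, the same lemma shows that $L(0)$ occurs in no Verma module other than $M_\kappa(0)$. So the right hand side of the inequality is the multiplicity of $L(0)$ in $L(\mu)\ot V^*$. This bounds $\dim\Hom(M_\kappa,L(\mu)\ot V^*)$.
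\end{proof}

\subsection{Harish-Chandra bimodules and category $\cO$}
The next statement is a quantum form of theorems of Kostant and Bernstein--Gelfand \cite{BG}; compare \cite{Joseph}. We include a proof which covers every $q$ that is not a root of unity. Its first half follows Baumann \cite{Bau}, and its second half is the usual determinant argument.

\begin{proposition}\label{prop:Kostant}
The map $R\ot_Z\Hom_\cC(V,V')\to\Hom(M\ot V,M\ot V')$ is an isomorphism.
\end{proposition}

\begin{proof}
By duality we may take $V'=\un$. Then $\Hom_\cC(V,\un)=\bigoplus_\nu\mathcal H_\nu$, where $\mathcal H_\nu=\Hom_U(V,V_\nu\ot V_\nu^*)$. For $a\in\mathcal H_\nu$, the exponents of $F_0(a)\in R\ot V[0]^*$ are weights of $V_\nu$. Up to a nonzero scalar, the coefficient of $y^\nu$ is the component of $a$ along the product of a highest and a lowest weight vector. By \cite[\S23.3]{Lus}, this component identifies $\mathcal H_\nu$ with the space of functionals on $V[0]$ which kill $V[0]\cap f_i^{\pair\nu{\alpha_i}+1}V$ for all $i$.

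Each subspace $f_i^nV$ is spanned by part of the canonical basis of $V$ \cite{Kas}. So there are a basis $\xi_1,\dots,\xi_d$ of $V[0]^*$ and weights $\nu_j\in\sum_i\Z_{\ge0}\omega_i$ such that $\mathcal H_\nu$ corresponds to the span of those $\xi_j$ for which $\nu-\nu_j$ is dominant. Let $a_j\in\mathcal H_{\nu_j}$ correspond to $\xi_j$.

The $a_j$ generate $\Hom_\cC(V,\un)$ over $Z$. Indeed, from $a\in\mathcal H_\nu$ we can subtract a linear combination of the $\ch(V_{\nu-\nu_j})a_j$ so that all exponents of $F_0$ become $<\nu$. Looking at a maximal $\nu'$ for which the difference has a component in $\mathcal H_{\nu'}$, we see that the difference lies in $\bigoplus_{\nu'<\nu}\mathcal H_{\nu'}$. We conclude by induction.

It remains to show that the $a_j$ form an $R$-basis of $\Hom(M\ot V,M)$. This module embeds in $R\ot V[0]^*$ via $F_0$, by \eqref{eq:split}. Apply Lemma \ref{lem:subgeneric} with $\mu=0$ and $n\geq1$. It shows that the image has corank at least $\dim V[n\beta]$ modulo any height one prime containing $y^\beta-q_\beta^{2n}$. So the determinant of any $d$ elements of the image is divisible by
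\[
\delta=\prod_{\beta>0}\prod_{n\ge1}(y^\beta-q_\beta^{2n})^{\dim V[n\beta]}.
\]
Put $d_\beta=\sum_{n\ge1}\dim V[n\beta]$. Counting dimensions gives $\sum_j\pair{\nu_j}{\alpha_i}=d_{\alpha_i}$, so that $\sum_j\nu_j=\frac12\sum_{\beta>0}d_\beta\beta$. The determinant of the $F_0(a_j)$ is nonzero, by its leading term. Its Newton polytope lies in the convex hull of $W\cdot\sum_j\nu_j$, hence in the $W$-invariant polytope $\sum_{\beta>0}d_\beta[-\beta/2,\beta/2]$. This is a translate of the Newton polytope of $\delta$. So the determinant is $\delta$ times a unit, and Cramer's rule finishes the proof.
\end{proof}

\subsection{Intertwiners}\label{sec:intertwiners}
Fix a simple root $\alpha$, with reflection $s$. We recall the operators of the dynamical Weyl group \cite{TV,EV} in our conventions. The symbol $\doteq$ denotes equality up to a nonzero constant independent of $t$.

\begin{proposition}\label{prop:A}
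There are maps $A_\mu=A^V_\mu\colon V[s\mu]\to V[\mu]$, which are rational functions of $Y=y^\alpha$, regular and invertible for $Y\notin q_\alpha^{2\Z}$, with the following properties.
\begin{enumerate}
\item $F_\mu(a)(t)\,A_\mu(t)=A_\mu(t)\,F_{s\mu}(a)(st)$ for all morphisms $a$ of $\cC$.
\item $J(t)\,A^{V\ot V'}(t)=\big(\bigoplus_{\mu,\nu}A^V_\mu(t)\ot A^{V'}_\nu(t+\mu)\big)J(st)$.
\item Let $u$ be a lowest weight vector of an $\alpha$-string of dimension $\ell+1$ which meets $V[\mu]$. Put $k=\pair\mu\alpha$ and $\ell_\pm=(\ell\pm k)/2$. Then
\[
A_\mu(e^{\ell_-}u)\doteq\prod_{i=1}^{\ell_+}\frac{1-q_\alpha^{2i}Y}{1-q_\alpha^{2(k-i)}Y}\;e^{\ell_+}u .
\]
If $\ell=0$, then $A_\mu u=u$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $p=q_\alpha$. If $Y(t)=p^{2n}$ with $n\ge1$, then by \eqref{eq:sl2} there is an embedding
\[
\iota_t\colon M_{st}\to M_t,\qquad v\mapsto b_nf^nv,\qquad b_n=p^{n^2/2}\prod_{i=1}^n(1-p^{2i})^{-1}.
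\]
Let $t$ be a generic point of this divisor, with $n$ large. By Lemma \ref{lem:link}(1), the central characters in \eqref{eq:split} are distinct at $t$ and at $st$, so the splitting is defined at both points. Put $m=n+k$. The part of $M_{t+\mu}$ lying $m\alpha$ below $v$ is spanned by $f^mv$. So $\iota_t\ot\id$ has the form $\bigoplus_\mu\iota_{t+\mu}\ot A_\mu(t)$. Properties (1) and (2) hold at $t$ by construction.

To compute $A_\mu(t)$, put $N_j(Y)=\prod_{i=1}^jc_i(1-p^{-2i}Y)$, so that $e^jf^jv=N_j(Y)v$. Applying $e^{\ell_\pm}$ shows that the $\mu$-component of $v\ot u\in M_t\ot V$ and the $s\mu$-component of $v\ot u\in M_{st}\ot V$ are respectively
\[
N_{\ell_+}(p^{2m})^{-1}f^{\ell_+}v\ot e^{\ell_+}u,\qquad N_{\ell_-}(p^{-2m})^{-1}f^{\ell_-}v\ot e^{\ell_-}u .
\]
Since $f^nv\ot u=p^{\ell n}f^n(v\ot u)$ and $n+\ell_+=m+\ell_-$, we obtain
\[
A_\mu(t)\,e^{\ell_-}u=p^{\ell n}\,\frac{b_n}{b_m}\,\frac{N_{\ell_-}(p^{-2m})}{N_{\ell_+}(p^{2m})}\,e^{\ell_+}u .
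\]
The powers of $p^n$ cancel because $\ell-k-2\ell_-=0$, and what remains is (3). So the $A_\mu(t)$ are the values of one rational function. The points $t$ considered are Zariski dense, so (1) and (2) hold identically.
\end{proof}

For each $w\in W$ fix a reduced word. Composing along it gives maps $A_{w,\mu}(t)\colon V[w\mu]\to V[\mu]$ which satisfy (1) and (2) with $w$ in place of $s$. They depend only on the values of the roots at $t$, and are regular and invertible at nonintegral points.

\section{Extensions of $\dHK$ via a stratification}\label{sec:Ext}

\subsection{The stratification}
List the dominant weights as $\lambda_1,\lambda_2,\dots$, with nondecreasing norms. Put
\[
\Lambda_j=\bigoplus_{i,i'\le j}\Hom_\cC(V_{\lambda_i},V_{\lambda_{i'}}),\qquad R_j=R^{W_{\lambda_j}},
\]
where $W_\lambda$ is the stabilizer of $\lambda$. Let $\varepsilon\in\Lambda_j$ be the unit of $\Lambda_{j-1}$.

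\begin{theorem}\label{thm:strat}
The functor $F_{\lambda_j}$ defines a surjection $\Lambda_j\to R_j$. If $\mathfrak J$ is its kernel, then multiplication $\Lambda_j\varepsilon\ot^{\mathbb L}_{\Lambda_{j-1}}\varepsilon\Lambda_j\to\mathfrak J$ is a quasi-isomorphism.
\end{theorem}

\begin{proof}
Write $\lambda=\lambda_j$. This weight occurs once in $V_\lambda$, and not at all in $V_{\lambda_i}$ for $i<j$. So $F_\lambda$ is a homomorphism $\Lambda_j\to R$, and it lands in $R_j$ by Proposition \ref{prop:A}(1).

Choose a homomorphism $\operatorname{val}\colon\K^\times\to\Q$ with $\operatorname{val}(q^a)=a$. For a closed point $t\in H$, define $\operatorname{Re}t\in X\ot\Q$ by $\operatorname{val}y^\eta(t)=2(\eta,\operatorname{Re}t)$. Every $W$-orbit contains a point with $\operatorname{Re}t$ dominant. By flatness it suffices to prove the theorem after applying $S\ot_Z-$, where $S$ is the local ring of $H$ at such a point. Put $P_i=M_S\ot V_{\lambda_i}$. By Proposition \ref{prop:Kostant}, $S\ot_Z\Lambda_j=\End(P)$, where $P=\bigoplus_{i\le j}P_i$.

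\emph{Step 1: projectivity.} A standard module $N$ decomposes functorially according to the characters of $Z$ modulo the maximal ideal of $S$. The summand belonging to $\chi_0$ is filtered by modules $M_S(\mu)$ with $t+\mu\in Wt$. For these, $\mu\in W\operatorname{Re}t-\operatorname{Re}t$, so $(\mu,\rho)\le0$. Hence this summand vanishes in the degrees $\alpha_i$, and $\Hom(M_S,N)$ is its degree zero part. It follows that $\Hom(P_i,-)$ is exact on standard modules, with values in finite free $S$-modules.

\emph{Step 2: a canonical filtration.} Suppose $\Ext^1(M_S(\mu),M_S(\nu))\ne0$. The integer $n$ of Lemma \ref{lem:link} equals $\pair{\operatorname{Re}t}\beta\ge0$. So either $(\mu,\mu)>(\nu,\nu)$, or $n=0$ and $\mu=s_\beta\nu$. We can therefore reorder the flag of any standard module $N$ to get submodules $N_{\le1}\subset N_{\le2}\subset\cdots$, with $\gr_iN$ filtered by the $M_S(\mu)$ for $\mu\in W\lambda_i$. Morphisms preserve these submodules, as one sees over $\Frac R$. Put $Q_i=\gr_iP_i$, which is a quotient of $P_i$, and write $Q=Q_j$.

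Let $N=M_S\ot V$. By Step 1 we have a surjection onto a free $S$-module,
\[
S\ot_Z\Hom_\cC(V_\lambda,V)=\Hom(P_j,N_{\le j})\to\Hom(P_j,\gr_jN)=\Hom(Q,\gr_jN).
\]
Its kernel is the common kernel of the $F_{w\lambda}$, $w\in W$. Let $E(V)\subset R\ot V[\lambda]$ be the image of $\Hom_\cC(V_\lambda,V)$ under $F_\lambda$. The ring $S\ot_ZR$ embeds in $\prod_{w\in W}\Frac R$, and $w(F_\lambda)$ is conjugate to $F_{w\lambda}$ by Proposition \ref{prop:A}(1). So the map to $S\ot_ZE(V)$ has the same kernel, and
\begin{equation}\label{eq:EV}
\Hom(Q,\gr_jN)=S\ot_ZE(V).
\end{equation}
In particular $\End(Q)\subset S\ot_ZR_j\subset\prod_{\mu\in W\lambda}S$.

\emph{Step 3: codimension one.} Localize at a height one prime $\fp$ of $S$, with residue field $\kappa$. We claim that $\End(Q)$ then equals $S\ot_ZR_j$, and that $\gr_jN$ is a summand of a sum of copies of $Q$. If $\fp$ contains no $y^\beta-1$, then $Q$ and $\gr_jN$ are direct sums of Verma modules, and both claims are clear.

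Suppose $y^\beta-1\in\fp$, and write $s=s_\beta$. By Lemma \ref{lem:link}, $N$ is a direct sum of blocks indexed by the orbits $\{\mu,s\mu\}$. A block with $s\mu=\mu$ is a sum of Verma modules. Otherwise we may take $\pair\mu\beta>0$. The block is then an extension of $M_{S_\fp}(s\mu)^d$ by $M_{S_\fp}(\mu)^d$, where $d=\dim V[\mu]$.

The translate by $\mu$ of the generic point of $\fp$ has trivial stabilizer, so $H\to H/W$ is \'etale there. Since $\chi_{s\mu}=s\circ\chi_\mu$, the locus $\chi_\mu=\chi_{s\mu}$ agrees near $\fp$ with the fixed scheme of $s$, which is smooth. So $\chi_\mu(r)-\chi_{s\mu}(r)$ is a uniformizer for some $r\in Z$. This element kills $\Ext^1$, and the long exact sequence for multiplication by it gives
\[
\Ext^1(M_{S_\fp}(s\mu),M_{S_\fp}(\mu))\cong\Hom(M_\kappa(s\mu),M_\kappa(\mu)).
\]
Apply Lemma \ref{lem:subgeneric} with $n=0$. As $\dim V[\mu]=\dim V[s\mu]$ for all $V$, it shows that $c=1$ and that $\Hom(N,L(\mu))=0$. By the first fact, the displayed group has dimension at most one, so the block is classified by a $d\times d$ matrix over $\kappa$. By the second, the block has no quotient $M_{S_\fp}(\mu)$, so this matrix is invertible. The block is thus a sum of $d$ copies of the corresponding block of $Q$.

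The endomorphisms of this block of $Q$ include the scalars and $r$. So they include all pairs in $S_\fp\times S_\fp$ which are congruent modulo $\fp$. Elements of $S\ot_ZR_j$ satisfy this congruence, because $s$ acts trivially on $\kappa$. Both claims follow.

\emph{Step 4: conclusion.} The free $S$-modules $\End(Q)\subset S\ot_ZR_j$ agree in codimension one, so they are equal. As $t$ was arbitrary, $\Lambda_j\to R_j$ is surjective. By \eqref{eq:EV}, the $R_j$-module $E(V)$ is finite and projective over $Z$. So it is a maximal Cohen--Macaulay module over the regular ring $R_j$, and hence is projective. In each degree, the evaluation map
\[
\Hom(Q,\gr_jN)\ot_{\End(Q)}Q\to\gr_jN
\]
is thus a map of finite free $S$-modules. It is an isomorphism in codimension one by Step 3, hence an isomorphism. So $\gr_jN$ is a summand of a sum of copies of $Q_j$, for every $j$ and $V$.

Let $\mathcal T$ be the thick subcategory of the derived category of right $\End(P)$-modules generated by $\varepsilon\End(P)$. The sequences $0\to(P_i)_{\le i-1}\to P_i\to Q_i\to0$ show by induction that $\Hom(P,Q_i)\in\mathcal T$ for $i<j$. Hence $S\ot_Z\mathfrak J=\Hom(P,P_{\le j-1})$ lies in $\mathcal T$. For every $T\in\mathcal T$ the map $T\varepsilon\ot^{\mathbb L}_{\varepsilon\End(P)\varepsilon}\varepsilon\End(P)\to T$ is a quasi-isomorphism, since this holds for the generator. Finally $\mathfrak J\varepsilon=\Lambda_j\varepsilon$.
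\end{proof}

\begin{corollary}\label{cor:LES}
Let $z\in G$ be central of finite order. There is a long exact sequence
\[
\cdots\to\HH_n(\Lambda_{j-1},z)\to\HH_n(\Lambda_j,z)\to\Omega^n\big((H/W_{\lambda_j})^z\big)\to\cdots,
\]
in which the second map sends $(a_0,\dots,a_n)$ to the restriction of $\frac1{n!}F_{\lambda_j}(a_0)\,dF_{\lambda_j}(a_1)\cdots dF_{\lambda_j}(a_n)$.
\end{corollary}

\begin{proof}
Take the twisted Hochschild homology of $\Lambda_j$ with coefficients in $0\to\mathfrak J\to\Lambda_j\to R_j\to0$. By Theorem \ref{thm:strat} and cyclic invariance, the first term gives $\HH_\bullet(\Lambda_{j-1},z)$. The theorem also gives $\mathfrak J\ot^{\mathbb L}_{\Lambda_j}R_j=0$, so the third term gives $\HH_\bullet(R_j,z)$. As $R_j$ is smooth, the twisted Hochschild--Kostant--Rosenberg theorem \cite{Bar} identifies this with the differential forms on the fixed locus, by the stated formula.
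\end{proof}

\subsection{Fixed loci}\label{sec:fixed}
Let $J$ be a set of simple roots, with Weyl group $W_J$ and root system $\Phi_J$. Then $R^{W_J}$ is a polynomial ring over $\K[X^{W_J}]$ in the $W_J$-orbit sums of the $y^{\omega_i}$, $i\in J$. A central element $z$ multiplies the $i$th orbit sum by $\omega_i(z)$. So $(H/W_J)^z$ is nonempty exactly when every character fixed by $W_J$ is trivial on $z$. Call a parabolic subgroup of $W$ with this property \defterm{$z$-admissible}. The property is invariant under conjugation.

If $z\notin[G,G]$, no subgroup is $z$-admissible, and $\HH_\bullet(\cC,z)=0$ by Corollary \ref{cor:LES}. Assume from now on that $z\in[G,G]$, and put $I=\{i\mid\omega_i(z)\ne1\}$. Then $W_J$ is $z$-admissible exactly when $I\subset J$. In this case $(H/W_J)^z$ is smooth and irreducible, of dimension $\dim H-|I|$. The character lattice of $H_z$ is $X_z=X^{W_I}$, and $(H/W_I)^z=H_z$. Put
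\[
N_z=N_W(W_I),\qquad\Sigma=\{t\in H\mid zt\in W_It\},
\]
so that $W_z=N_z/W_I$. The next lemma is implicit in \cite{BFM}.

\begin{lemma}\label{lem:fixed}
\begin{enumerate}
\item If $t\in\Sigma$ and $wt=zt$ with $w\in W_I$, then $X^w=X_z$. For $\beta\in\Phi_I$, the value $y^\beta(t)$ is a root of unity different from $1$.
\item $\Sigma$ is a finite union of cosets of $(H^{W_I})^\circ$, and $\Sigma\to H_z$ is a $W_I$-torsor. The generic points of $\Sigma$ are nonintegral.
\item If $I\subset J$, then $\Omega^\bullet((H/W_J)^z)=\Omega^\bullet(\Sigma)^{N_z\cap W_J}$.
\item For dominant $\lambda$, the set $W\lambda\cap X_z$ is $N_z\lambda$ if $\lambda\in X_z$, and is empty otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every character fixed by $w$ is trivial on $z=w(t)t^{-1}$. So the pointwise stabilizer of $X^w$ is $z$-admissible, and has rank at least $|I|$. Hence $X^w=X_z$. It follows that $(1-w^{-1})\Z\Phi_I$ has finite index in $\Z\Phi_I$. Its elements are trivial on $t$, so $y^\beta(t)$ is a root of unity.

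The root system $\Phi_t=\{\beta\in\Phi_I\mid y^\beta(t)=1\}$ is stable under $w$, and its Weyl group fixes $t$. After changing $w$ by this Weyl group we may assume that $w$ fixes the sum of the positive roots of $\Phi_t$. This sum then lies in $X_z\cap\Z\Phi_I=0$, so $\Phi_t$ is empty.

(2) The set $\Sigma$ is the preimage of $(H/W_I)^z$. It is stable under the torus $(H^{W_I})^\circ$, which has the same dimension. Since $H/W_I$ is smooth, stabilizers in $W_I$ are generated by reflections. They are therefore trivial on $\Sigma$ by (1). Roots outside $\Phi_I$ are nonconstant on each coset.

(3) The map $\Sigma/(N_z\cap W_J)\to(H/W_J)^z$ is a finite map of irreducible varieties of the same dimension. An element of $W$ which sends a generic point of $\Sigma$ into $\Sigma$ preserves $(H^{W_I})^\circ$, and so lies in $N_z$. Thus the map is birational, and hence an isomorphism. When a smooth variety has a smooth quotient by a finite group, the forms on the quotient are the invariant forms \cite{Brion}.

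(4) Let $\mu\in X_z$ and $u\mu=\lambda$. Then $uW_Iu^{-1}\subset W_\lambda$. After changing $u$ by $W_\lambda$, this subgroup is standard. It is $z$-admissible of rank $|I|$, so it equals $W_I$.
\end{proof}

\subsection{The derived radial part map}
On each component of $\Sigma$ there is a unique $w\in W_I$ with $wt=zt$. The operators $A_{w,\mu}$ involve only roots in $\Phi_I$. By Lemma \ref{lem:fixed}(1) they are regular and invertible on that component. For $\mu\in X_z$, Proposition \ref{prop:A}(1) reads
\begin{equation}\label{eq:twist}
F_\mu(a)\,A_{w,\mu}=A_{w,\mu}\,F_\mu(z(a))\qquad\text{on }\Sigma .
\end{equation}
If $\mu\in X_z\cap W\lambda$, then $A_{w,\mu}=1$ on the line $V_\lambda[\mu]$, by the case $\ell=0$ of Proposition \ref{prop:A}(3).

\begin{definition}
Let $\varphi_z\colon C_\bullet(\cC,z)\to B_\Sigma:=\bigoplus_{\mu\in X_z}\Omega^\bullet(\Sigma)\,x^\mu$ be the map
\[
\varphi_z(a_0,\dots,a_n)=\frac1{n!}\sum_{\mu\in X_z}\tr\big(A_{w,\mu}\,F_\mu(a_0)\,dF_\mu(a_1)\cdots dF_\mu(a_n)\big)\big|_\Sigma\;x^\mu .
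\]
The algebra $B_\Sigma$ has the relations $x^\mu r=\tau_\mu(r)x^\mu$ and zero differential. For $z=1$ we have $\Sigma=H$ and $w=1$, and we write $\varphi\colon C_\bullet(\cC)\to B$.
\end{definition}

By Lemma \ref{lem:fixed}(2), $B_\Sigma^{N_z}=(\cD_q(H_z)\ot\ext\fh_z^*)^{W_z}$.

\begin{proposition}\label{prop:phi}
The map $\varphi_z$ is a chain map, and induces an algebra homomorphism $\HH_\bullet(\cC,z)\to B_\Sigma^{N_z}$. The map $\varphi$ is a homomorphism of dg algebras.
\end{proposition}

\begin{proof}
Consider a functor $F$ to finite free modules over a commutative algebra, together with an isomorphism $A\colon F\circ z\to F$. Then $(a_0,\dots,a_n)\mapsto(AF(a_0),F(a_1),\dots,F(a_n))$ is a chain map to an untwisted Hochschild complex, and isomorphic pairs $(F,A)$ give homotopic maps. By \eqref{eq:twist}, each coefficient of $\varphi_z$ is such a map, followed by the matrix trace and the Hochschild--Kostant--Rosenberg map. So $\varphi_z$ is a chain map. Identities between its values on cycles may be checked at a generic point $t$ of $\Sigma$, using any isomorphic pair.

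Let $u\in N_z$ and $\mu\in X_z$. The two composites
\[
A_{w,\mu}(t)\,A_{u,\mu}(zt),\qquad A_{u,\mu}(t)\,A_{uwu^{-1},u\mu}(ut)
\]
are isomorphisms of functors $F_{u\mu}(zut)\to F_\mu(t)$. The point $t$ is nonintegral. By \eqref{eq:split} and Proposition \ref{prop:Kostant}, the $F_\mu(a)(t)$ span all linear maps between $\mu$-weight spaces. So the two composites differ by a scalar. They agree on an extremal weight line, because $A_{u,\mu}(zt)=A_{u,\mu}(t)$. Thus $A_{u,\mu}(t)$ is an isomorphism of pairs, and $\varphi_z$ sends cycles to $N_z$-invariants.

By \eqref{eq:J} and Proposition \ref{prop:A}(2), $J(t)$ identifies the pair $(F_\eta(-\ot-),A_{w,\eta})$ on $\cC\ot\cC$ with the pair
\[
\Big(\bigoplus_{\mu+\nu=\eta}F_\mu\ot\tau_\mu F_\nu,\ \bigoplus_{\mu+\nu=\eta}A_{w,\mu}\ot\tau_\mu A_{w,\nu}\Big).
\]
The second operator maps the summand $(w\mu,w\nu)$ to the summand $(\mu,\nu)$. So only $\mu,\nu\in X^w=X_z$ contribute to the trace. For chains of degrees $n$ and $n'$, all $\binom{n+n'}n$ signed shuffles contribute the same form. This proves multiplicativity on homology.

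For $z=1$ the conjugation by $J$ is not needed. By \eqref{eq:triang}, all the matrices in the trace are block triangular, so they may be replaced by their diagonal blocks already on chains.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}\label{sec:proofA}
We first show, for $G=\wt G$, that $\varphi_z\colon\HH_\bullet(\cC,z)\to B_\Sigma^{N_z}$ is an isomorphism. By Morita invariance, the source is the direct limit of the $\HH_\bullet(\Lambda_j,z)$. Let $\mathcal F_j\subset B_\Sigma^{N_z}$ consist of the elements which involve only $x^\mu$ with $\mu\in W\lambda_1\cup\dots\cup W\lambda_j$. Then $\varphi_z$ maps $\HH_\bullet(\Lambda_j,z)$ to $\mathcal F_j$. By Lemma \ref{lem:fixed}(3) and (4), the coefficient of $x^{\lambda_j}$ gives an exact sequence
\[
0\to\mathcal F_{j-1}\to\mathcal F_j\to\Omega^\bullet\big((H/W_{\lambda_j})^z\big)\to0 ,
\]
where the last term is zero if $\lambda_j\notin X_z$. Since $A_{w,\lambda_j}=1$ on $V_{\lambda_j}[\lambda_j]$, the sequence of Corollary \ref{cor:LES} maps to this one by the identity on the third term.

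By induction $\HH_\bullet(\Lambda_{j-1},z)\cong\mathcal F_{j-1}$. In particular $\HH_\bullet(\Lambda_{j-1},z)$ injects into $\HH_\bullet(\Lambda_j,z)$, so the long exact sequence breaks into short ones. Hence $\HH_\bullet(\Lambda_j,z)\cong\mathcal F_j$.

Now let $G=\wt G/\Pi$ be arbitrary. The maps $\varphi_z$ for $\wt G$ respect the two gradings of Section \ref{sec:isog}. On the target these are given by the exponents of $x$ and of $y$ modulo $X$. Taking the parts of degree zero and applying Proposition \ref{prop:isog} completes the proof.\qed

\section{Hochschild cohomology of the quantum torus}\label{sec:HH}

From now on $G$ is an arbitrary connected reductive group.

\subsection{The Weyl group decomposition}
Let $\Gamma=X\oplus X$. It acts on any $D$-bimodule $N$ through conjugation by the monomials $y^\lambda x^\mu$. As $D$ is a twisted group algebra of $\Gamma$, we have $\HH^\bullet(D,N)=\rH^\bullet(\Gamma,N)$, compatibly with products. We write $\cdot$ for the product on $\rH^\bullet(\Gamma,D\#W)$, on which $W$ acts by conjugation. Let $d(w)$ be the rank of $X/X^w$. The decomposition below is the analogue for quantum tori of that of \cite{AFLS}.

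\begin{lemma}\label{lem:HH}
\begin{enumerate}
\item Restriction to $D^W$, followed by the map $aw\mapsto a$ on coefficients, is a $W$-equivariant isomorphism
\[
\bigoplus_{w\in W}\rH^\bullet(\Gamma,Dw)\cong\HH^\bullet(D^W,D).
\]
If $c$ lies in the $w$-component, then $c\cup c'=c\cdot w^{-1}(c')$.
\item If a class in $\HH^\bullet(D^W,D)\ot\ext\fh^*$ is restricted from $\HH^\bullet(B^W,B)$, then its $s_\beta$-component is divisible by $\beta$.
\item $\rH^i(\Gamma,Dw)=0$ for $i<2d(w)$, and a reflection $s$ acts trivially on $\rH^2(\Gamma,Ds)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The algebra $D$ is simple, and $W$ acts by outer automorphisms. So $D\#W$ is simple \cite[Chapter 2]{Mon}, and there are $a_i,b_i\in D$ with $\sum_ia_iw(b_i)=\delta_{w,1}$. That is, $D$ is a Galois extension of $D^W$. It is therefore finite projective over $D^W$ on both sides, and $D\#W=\End_{D^W}(D)$. The isomorphism follows by adjunction. Equivariance and the product formula are immediate on cochains.

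(2) The same $a_i,b_i$ show that $B$ is Galois over $B^W$. So $\HH^\bullet(B^W,B)=\bigoplus_w\HH^\bullet(B,Bw)$, compatibly with (1); here we use the Koszul sign rule. An element $\xi\in\fh^*$ is central in the graded algebra $B$, so its left and right actions on $\HH^\bullet(B,Bw)$ agree. Thus $\xi-w\xi$ acts by zero. For $w=s_\beta$, this says that the component is killed by exterior multiplication by $\beta$.

(3) Write $\Gamma=\Gamma^w\times\Z^{2d(w)}$. Then $Dw$ is a direct sum of modules, each the tensor product of a character of $\Gamma^w$ with $\K[\Z^{2d(w)}]$. The cohomology of $\Z^r$ with coefficients in $\K[\Z^r]$ is $\K$, placed in degree $r$. The K\"unneth formula gives the vanishing.

By Poincar\'e duality, $\rH^2(\Gamma,Ds)$ is the space of coinvariants of $\Gamma/\Gamma^s\cong\Z^2$ on $(Ds)^{\Gamma^s}$, twisted by the orientation of $\Z^2$. The reflection acts on $\Z^2$ by $-1$, which preserves the orientation. It acts trivially on coinvariants, because $s(a)s=a^{-1}(as)a$ for a monomial $a$.
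\end{proof}

\subsection{The classes $\zeta_w$}
The group $\wt\Gamma=\wt X\oplus\wt X$ also acts on $Dw$, since $(1-w)\wt X$ lies in the root lattice. The conjugates of $w$ span a direct summand
\[
I_w\cong\K[\wt\Gamma/\wt\Gamma^w]\quad\text{of}\quad Dw .
\]
A basis $\eta_1,\dots,\eta_d$ of $\wt X/\wt X^w$ gives a basis $y^{\eta_1},x^{\eta_1},\dots,y^{\eta_d},x^{\eta_d}$ of $\wt\Gamma/\wt\Gamma^w$, whose orientation does not depend on the choice.

\begin{definition}
Take the class in $\rH^{2d(w)}(\wt\Gamma/\wt\Gamma^w,I_w)$ which is Poincar\'e dual to $w\in\rH_0$. Let $\zeta_w\in\rH^{2d(w)}(\Gamma,Dw)$ be its pullback. For a root $\beta$ put $\zeta_\beta=\zeta_{s_\beta}$.
\end{definition}

The pullback to $\wt\Gamma$ is nonzero by the K\"unneth formula, and restriction to a subgroup of finite index is injective. So $\zeta_w\ne0$. Clearly $u(\zeta_w)=\zeta_{uwu^{-1}}$.

Suppose that $\{\beta,\gamma\}$ is, up to signs, $W$-conjugate to a pair of distinct simple roots, and let $w=s_\beta s_\gamma$. Then $(\beta^\vee,\gamma^\vee)\colon\wt X\to\Z^2$ is onto. So $\wt\Gamma/\wt\Gamma^w=\wt\Gamma/\wt\Gamma^{s_\beta}\times\wt\Gamma/\wt\Gamma^{s_\gamma}$, and multiplication identifies $I_{s_\beta}\ot I_{s_\gamma}$ with $I_w$. By the K\"unneth formula,
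\begin{equation}\label{eq:zeta}
\zeta_\beta\cdot\zeta_\gamma=\zeta_{s_\beta s_\gamma}.
\end{equation}

\begin{proposition}\label{prop:square}
Put $\zeta=\sum_{\beta>0}\zeta_\beta\ot\beta$. Let $\alpha_1\neq\alpha_2$ be simple roots, and let $w=s_{\alpha_1}s_{\alpha_2}$ have order $m$. Then the $w$-component of $\zeta\cup\zeta$ is
\[
(m-2)\,\zeta_w\ot(\alpha_1\wedge\alpha_2).
\]
\end{proposition}

\begin{proof}
The class $\zeta_\beta\cup\zeta_\gamma=\zeta_\beta\cdot\zeta_{s_\beta\gamma}$ lies in the component $s_\gamma s_\beta$. If $s_\gamma s_\beta=w$, then $\beta$ and $\gamma$ lie in the plane spanned by $\alpha_1,\alpha_2$. List the positive roots of this plane by angle, as $\alpha_1=\beta_1,\dots,\beta_m=\alpha_2$. The pairs $(\beta,\gamma)$ which occur are $(\beta_j,\beta_{j+1})$ for $j<m$, and $(\beta_m,\beta_1)$. Up to signs, each is conjugate to $\{\alpha_1,\alpha_2\}$ under the dihedral group. So each gives $\zeta_\beta\cup\zeta_\gamma=\zeta_w$, by \eqref{eq:zeta}. Finally $\beta_j\wedge\beta_{j+1}=\alpha_1\wedge\alpha_2$, while $\beta_m\wedge\beta_1=-\alpha_1\wedge\alpha_2$.
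\end{proof}

\subsection{A residue formula for $\zeta_\alpha$}\label{sec:residue}
Fix a simple root $\alpha$, with reflection $s$ and $Y=y^\alpha$. Let $D'$ be the localization of $D$ at all $Y-q_\alpha^{2n}$, $n\in\Z$. Put
\[
p_n=\frac Y{Y-q_\alpha^{2n}},\qquad u_n=p_n\,x^{-n\alpha}s\in D's .
\]
A direct computation gives
\begin{equation}\label{eq:un}
x^\nu u_nx^{-\nu}=u_{n-\pair\nu\alpha},\qquad y^\nu u_ny^{-\nu}=(q_\alpha^{-2n}Y)^{\pair\nu\alpha}u_n .
\end{equation}
In particular $u_n$ commutes with $R$ modulo $Ds$. So the commutator with the formal sum $\sum_{n<0}u_n$ is a well defined derivation $D\to(D'/D)s$. We write it as $a\mapsto\psi(a)s$. Writing $[\,\cdot\,]$ for the indicator of a condition, we have, for $r\in R$,
\begin{equation}\label{eq:psi}
\psi(rx^\nu)=\sum_{n\in\Z}\big([n<0]-[n+\pair\nu\alpha<0]\big)\,r\,p_n\,x^{s\nu-n\alpha}.
\end{equation}
The restriction of $\psi$ to $D^W$ is a derivation $D^W\to D'/D$.

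\begin{proposition}\label{prop:Tate}
The connecting map $\HH^1(D^W,D'/D)\to\HH^2(D^W,D)$ sends $\psi$ to $\pm\zeta_\alpha$, with a sign independent of $\alpha$.
\end{proposition}

\begin{proof}
By naturality it suffices to compute the connecting map on $\psi s\in\rH^1(\Gamma,(D'/D)s)$. Choose $\omega\in\wt X$ with $\pair\omega\alpha=1$. Let $\mathsf y,\mathsf x$ be the generators of $\wt\Gamma/\wt\Gamma^s=\Z^2$ given by $y^\omega,x^\omega$. By \eqref{eq:un}, $u_0$ generates a free $\K[\Z^2]$-module $E\subset D's$ of rank one, and $s=(1-\mathsf y^{-1})u_0$. So we have an exact sequence
\[
0\to I_s\to E\to\K[\mathsf x^{\pm1}]\to0 ,
\]
which maps to $0\to Ds\to D's\to(D'/D)s\to0$.

The group cocycle of $\psi s$ is pulled back from the cocycle of $\Z^2$ with values in $E/I_s$ given by $\mathsf y\mapsto0$, $\mathsf x\mapsto u_{-1}=\mathsf xu_0$. This cocycle and the exact sequence are defined over $\Z$, and do not depend on $\alpha$. The cocycle generates $\rH^1(\Z^2,\Z[\mathsf x^{\pm1}])\cong\Z$. The connecting map to $\rH^2(\Z^2,\Z[\Z^2])\cong\Z$ is an isomorphism, since $\rH^1(\Z^2,\Z[\Z^2])=0$ and $1-\mathsf y^{-1}$ acts by zero on cohomology.
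\end{proof}

\section{Higher products via intertwiners}\label{sec:higher}

By Section \ref{sec:Ext} we have a homomorphism of dg algebras $\varphi\colon\cA^1_G\to B$ which identifies the homology of $\cA_G^1$ with $B^W$. It sends cycles to invariants, but it need not send all chains to invariants. We now measure this defect.

\subsection{Poles and zeros of intertwiners}
Keep the notation of Section \ref{sec:residue}, and let $A_\mu$ be the intertwiners for $\wt G$ and $\alpha$. For $a\in\cA^1_G$ of degree zero, put
\[
\theta(a)=\sum_\mu\tr\big(F_\mu(a)\,\Theta_\mu\big)\,x^\mu\in D',\qquad\Theta_\mu=Y\frac{dA_\mu}{dY}A_\mu^{-1}.
\]
Thus $dA_\mu\,A_\mu^{-1}=\Theta_\mu\ot\alpha$.

\begin{proposition}\label{prop:theta}
Let $a,b\in\cA^1_G$ have degree zero, and let $c\in\cA_G^1$ have degree one. Then
\begin{enumerate}
\item $s\varphi(c)-\varphi(c)=\theta(\partial c)\ot\alpha$;
\item $\theta(ab)=\theta(a)\varphi(b)+\varphi(a)\theta(b)$, where $ab$ is the product in $\cA^1_G$;
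\item $\theta(a)\equiv\psi(\varphi(a))$ modulo $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to treat $G=\wt G$, and then to take parts of degree zero as in Section \ref{sec:isog}.

(1) Let $c=(a_0,a_1)$. By Proposition \ref{prop:A}(1), the coefficient of $x^\mu$ in $s\varphi(c)$ is
\[
\tr\Big(A_\mu^{-1}F_\mu(a_0)A_\mu\,d\big(A_\mu^{-1}F_\mu(a_1)A_\mu\big)\Big)=\tr\big(F_\mu(a_0)\,dF_\mu(a_1)\big)+\tr\big(F_\mu(a_0\circ a_1-a_1\circ a_0)\,\Theta_\mu\big)\ot\alpha .
\]

(2) Substitute \eqref{eq:J} and Proposition \ref{prop:A}(2) into $\tr(F(a\ot b)\,dA\,A^{-1})$. The Leibniz rule gives three terms. In two of them the derivative falls on $J(t)$ or on $J(st)$. Each of these is the trace of the product of a block diagonal matrix and a strictly block triangular one, and so vanishes. The remaining term is the right hand side.

(3) Put $k=\pair\mu\alpha$. By Proposition \ref{prop:A}(3), $\Theta_\mu$ acts on the strings of dimension $\ell+1$ by the scalar $\sum_{i=1}^{\ell_+}(p_{-i}-p_{i-k})$. Fix $n\in\Z$ and put $m=n+k$. Using $\ell\ge|k|$, the coefficient of $p_n$ in this scalar is
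\[
[1\le-n\le\ell_+]-[1\le m\le\ell_+]=\big([n<0]-[m>0]\big)\,\big[\ell\ge|m+n|\big].
\]
Let $\pi$ be the projection of $V[\mu]$ onto the strings with $\ell\ge|m+n|$, along the others. We claim that, if $[n<0]\ne[m>0]$, then
\begin{equation}\label{eq:trace}
\tr\big(F_\mu(a)\,\pi\big)\equiv\tr F_{\mu-m\alpha}(a)\mod(Y-q_\alpha^{2n}).
\end{equation}

Work over $S=R/(Y-q_\alpha^{2n})$. Let $\eta\in X$ satisfy $j=n+\pair\eta\alpha>0$. Then $Y$ acts by $q_\alpha^{2j}$ in degree $\eta$. By the second identity in \eqref{eq:sl2}, $e^j$ induces a natural transformation $F_{\eta-j\alpha}\to F_\eta$ of functors on $\cO_S$. On $M_S\ot V$ it is the map $e^j\colon V[\eta-j\alpha]\to V[\eta]$, which therefore intertwines $F_{\eta-j\alpha}(a)$ with $F_\eta(a)$. There are three cases.
\begin{itemize}
\item If $n\ge0$ and $m>0$, take $\eta=\mu$. The map $e^m\colon V[\mu-m\alpha]\to V[\mu]$ is injective, with the same image as $\pi$.
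\item If $n<0$ and $m<0$, take $\eta=\mu-m\alpha$. The map $e^{-m}\colon V[\mu]\to V[\mu-m\alpha]$ is surjective, with the same kernel as $\pi$.
\item If $m=0$, then $\pi=\id$.
\end{itemize}
In each case \eqref{eq:trace} follows. Thus
\[
\theta(a)\equiv\sum_{\mu,n}\big([n<0]-[m>0]\big)\tr F_{\mu-m\alpha}(a)\,p_n\,x^\mu\mod D .
\]
Put $\nu=\mu-m\alpha$. Then $n+\pair\nu\alpha=-m$ and $\mu=s\nu-n\alpha$. So the sum is $\psi(\varphi(a))$, by \eqref{eq:psi}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
By a \defterm{minimal model} we mean an $A_\infty$-structure $(m_n)_{n\ge2}$ on the algebra $B^W$, together with an $A_\infty$-quasi-isomorphism $i\colon B^W\to\cA^1_G$ such that $\varphi i_1$ is the inclusion $B^W\subset B$. Minimal models exist, and $\cA^1_G$ is formal exactly when there is one with $m_n=0$ for all $n\ge3$; see \cite{Kel}. The maps $m_n$ and $i_n$ have degrees $n-2$ and $n-1$.

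Put $g_n=\varphi i_n$, and let $\delta$ be the Hochschild differential. The $g_n$ form an $A_\infty$-morphism to $B$, which has zero differential. Its equations in arities three and four give
\begin{equation}\label{eq:Ainf}
m_3=\pm\delta g_2,\qquad\text{and, if }m_3=0,\qquad m_4=\pm\delta g_3\pm g_2\cup g_2 .
\end{equation}
Here and below the signs depend only on conventions.

\begin{lemma}\label{lem:g2}
Take a minimal model with $m_3=0$. Let $c\in\HH^2(D^W,D)\ot\fh^*$ be the class of the restriction of $g_2$ to $D^W$. Then $c=c_1\pm\frac12\zeta$, where $c_1$ is a $W$-invariant class in the component $w=1$.
\end{lemma}

\begin{proof}
By \eqref{eq:Ainf}, $g_2$ is a cocycle on $B^W$. So Lemma \ref{lem:HH} gives
\[
c=c_1+\sum_{\beta>0}h_\beta\ot\beta,\qquad h_\beta\in\rH^2(\Gamma,Ds_\beta),
\]
with $c_1$ in the component $w=1$. For $a,b\in D^W$ we have $\partial i_2(a,b)=\pm(i_1(a)i_1(b)-i_1(ab))$. Let $s=s_\alpha$ be a simple reflection. By Proposition \ref{prop:theta}(1) and (2),
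\[
sg_2(a,b)-g_2(a,b)=\pm\big(\theta i_1(a)\,b+a\,\theta i_1(b)-\theta i_1(ab)\big)\ot\alpha .
\]
By Proposition \ref{prop:theta}(3), the map $\theta i_1\colon D^W\to D'$ lifts $\psi$. So Proposition \ref{prop:Tate} gives
\[
sc-c=\epsilon\,\zeta_\alpha\ot\alpha,
\]
with a sign $\epsilon$ independent of $\alpha$.

Now compare components. The component $w=1$ shows that $c_1$ is invariant. The component $w=s$ gives $-2h_\alpha=\epsilon\zeta_\alpha$, by Lemma \ref{lem:HH}(3). The other components give $s(h_\beta)=h_{s\beta}$ for positive $\beta\ne\alpha$. By induction on the height of $\beta$, we get $h_\beta=-\frac\epsilon2\zeta_\beta$ for all $\beta>0$.
\end{proof}

Start with any minimal model. Let $\bar g_2$ be obtained by averaging the values of $g_2$ over $W$. It takes values in $B^W$, and $m_3=\pm\delta\bar g_2$ by \eqref{eq:Ainf}. Transport the structure along the $A_\infty$-isomorphism with components $(\id,-\bar g_2,0,\dots)$. This gives a minimal model in which $m_3=0$ and $g_2$ has average zero. For this model $c_1=0$ in Lemma \ref{lem:g2}. So by \eqref{eq:Ainf} the restriction of $m_4$ to $D^W$ has class $\pm\frac14\zeta\cup\zeta$.

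If $G$ has a simple factor of rank at least two, there are simple roots $\alpha_1,\alpha_2$ such that $w=s_{\alpha_1}s_{\alpha_2}$ has order $m\ge3$. By Proposition \ref{prop:square}, the $w$-component of $\zeta\cup\zeta$ is then nonzero.\qed

\subsection{Proof of Theorem \ref{thm:B}}
Suppose first that $G$ has a simple factor of rank at least two, and take $w$ as above. If $\cA_G$ were formal, then so would be $\cA^1_G$: compose the inclusion of the direct factor $B^W\subset\rH_\bullet(\cA_G)$, a formality morphism, and the map $\cA_G\to\cA^1_G$. We would then have a minimal model with $m_3=m_4=0$. By \eqref{eq:Ainf} and Lemma \ref{lem:g2}, the square of $c_1\pm\frac12\zeta$ would vanish.

The terms of this square which involve $c_1$ lie in the components of the identity and of the reflections. So its $w$-component is
\[
\tfrac14(m-2)\,\zeta_w\ot(\alpha_1\wedge\alpha_2)\ne0 .
\]
This is a contradiction.

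Conversely, suppose that $\wt G=\prod_iG_i$, where each $G_i$ is $\SL_2$ or a torus. Then $\wt\cC$ is monoidally Morita equivalent to the tensor product of the $\cC_{G_i}$. By the Eilenberg--Zilber theorem, for $z=(z_i)\in\Pi$ the dg algebra $C_\bullet(\wt\cC,z)$ is quasi-isomorphic to $\bigotimes_iC_\bullet(\cC_{G_i},z_i)$. This respects the two gradings by $\wt X/X$. By Proposition \ref{prop:isog}, it suffices to show that each factor is formal, compatibly with these gradings. We use the homology computed in Section \ref{sec:Ext}.

If $G_i$ is a torus, then either $z_i=1$ and $\varphi$ is a quasi-isomorphism, or the factor is acyclic. If $G_i=\SL_2$ and $z_i=-1$, the homology is $\K$, and the unit is a quasi-isomorphism. If $G_i=\SL_2$ and $z_i=1$, take the minimal model with $m_3=0$ constructed above. The construction can be made compatibly with the gradings, since $W$ preserves them. The homology lies in degrees $0$ and $1$, so $m_n=0$ for $n\ge4$ as well.\qed

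\end{document}
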